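# Every prime count occurs in a positive proportion of short intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every λ > 0 and every integer m ≥ 0, a positive proportion of the intervals (n, n + λ log n] contain exactly m primes. The lower bound is explicit, and it is uniform for λ and m up to a small multiple of log log x. The proof constructs a sieve weight under which the probability that n + a is prime can be prescribed separately for each shift a.

## 1. Introduction

Write $p_i$ for the $i$th prime, and put
$$D_{\lambda,m}(x)=\frac1x\#\{n\le x:\ \pi(n+\lambda\log n)-\pi(n)=m\}.$$
It is conjectured that $D_{\lambda,m}(x)\to\lambda^me^{-\lambda}/m!$. Gallagher [7] deduced this from a uniform prime tuples conjecture.

### Previous results

- Freiberg [5] proved $D_{\lambda,m}(x)\ge x^{-o(1)}$ for all fixed $\lambda$ and $m$.
- Mastrostefano [8] proved $\liminf D_{\lambda,m}(x)>0$ when $\lambda$ is below a threshold that is exponentially small in $m$.
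- Sono [15] made this explicit. For large $m$, $k=\lfloor e^{245m}\rfloor$ and $\lambda\ll k^{-4}(\log k)^{-2}$, he obtained $D_{\lambda,m}(x)\gg\lambda^ke^{-3k^4\log k}/(k^2\log k)$. He also treated shorter intervals, down to length $8e^\gamma k\log k$.
- OpenAI [12] proved that, for each fixed $\lambda$, a positive proportion of primes satisfy $p_{i+1}-p_i>\lambda\log p_i$. No dependence on $\lambda$ is stated. This gives $\liminf D_{\lambda,m}(x)>0$ for $m=0$ and, with an upper bound sieve, for $m=1$.

I know of no earlier result that gives a positive proportion for all $\lambda$ for any $m\ge2$.

### New results

**Theorem 1.** *Let $0<\varepsilon\le1$. There are positive constants $C,c,x_0$, depending only on $\varepsilon$, with the following property. Let $x\ge x_0$, let $\lambda>0$, let $m\ge0$ be an integer, and put*
$$k=Ce^{(4+\varepsilon)\max(\lambda,m)},\qquad \lambda_*=\tfrac12\min(1,\lambda).$$
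*If $\max(\lambda,m)\le c\log\log x$ and $\lambda\log x\ge k$, then*
$$\#\{n\le x:\ \pi(n+\lambda\log n)-\pi(n)=m\}\ge\lambda_*^{\,k}\,x,\tag{1}$$
$$\#\{p\le x:\ \pi(p+\lambda\log p)-\pi(p)=m\}\ge\lambda_*^{\,k}\,\pi(x).\tag{2}$$
*Both bounds also hold for intervals of the constant length $\lambda\log x$.*

In particular,
$$\liminf_{x\to\infty}D_{\lambda,m}(x)>0\qquad\text{for every }\lambda>0\text{ and every }m\ge0.$$
So Freiberg's count $x^{1-o(1)}$ is replaced by the correct order of magnitude $x$ in all cases. In Sono's range, the exponent $e^{245m}$ becomes $e^{(4+o(1))m}$. The case $m=0$ of (2) is a quantitative and uniform form of the theorem of [12]. Our constants remain far below the conjectured Poisson values.

The same construction gives two results on consecutive gaps.

**Theorem 2.**

*(a) There are absolute constants $C,c>0$ such that the following holds for large $x$. If $T\ge1$, $r\ge1$ is an integer and $Tr^2\le c\log\log x$, then at least $\exp(-e^{CTr^2})\pi(x)$ primes $p_i\le x$ satisfy $p_{i+j}-p_{i+j-1}>T\log x$ for all $1\le j\le r$.*

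*(b) Fix reals $\beta_1<\dots<\beta_5$ and $\sigma>0$. The indices $i$ for which $(p_{i+1}-p_i)/\log p_i$ is within $\sigma$ of some $\beta_l-\beta_j$ with $j<l$ have positive lower density.*

Statements of these types for infinitely many primes, without positive density, are due to Ford, Maynard and Tao [4] for (a). For (b) they are due to Banks, Freiberg and Maynard [1] with nine points, Pintz [14] with five, and Merikoski [11] with four.

### Method and credit

Our weight is the square of a truncated product of divisor sums, one for each shift. Several ingredients come from earlier work.

- The profile $1/\log d$ and the probabilistic treatment of the truncation come from the Maynard–Tao sieve [9].
- Suppressing the primes in a whole interval by a square weight of bounded second moment, while keeping a prime in the adjacent interval, is the strategy of [12].
- As I recall it, a truncated product of factors that vanish on primes is also the mechanism of [13].
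- Sliding an interval across a cluster of primes is from [5]. The use of an upper bound for prime pairs in Theorem 2 follows [1].

The new ingredient is Proposition 3. It gives a single weight that raises the density of primes at some shifts and lowers it at others, at an explicit cost and with uniform estimates.

## 2. Standard inputs and the main proposition

Besides the prime number theorem and Mertens' estimates, we use three standard results.

**(BV) Bombieri–Vinogradov with an exceptional prime removed.** For every large $X$ there is a number $B$, equal to $1$ or to a prime with $\log\log X\ll B\le e^{\sqrt{\log X}}$, such that for each fixed $\delta>0$,
$$\sum_{\substack{q\le X^{1/2-\delta}\\(q,B)=1}}\ \max_{t\le2X}\ \max_{(j,q)=1}\Big|\pi(t;q,j)-\frac{\pi(t)}{\varphi(q)}\Big|\ll_\delta Xe^{-c_0\sqrt{\log X}}.$$
Here $c_0>0$ is a constant, and $B$ is the largest prime factor of the Landau–Page exceptional modulus, if there is one. See [2, Chs. 14, 20, 28], [10, proof of Theorem 3.2] and [3, §7].

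**(FL) The fundamental lemma.** Let $P$ be a product of distinct primes $p\le z$, and forbid some residue classes modulo each $p\mid P$. Consider a finite set of integers. Suppose that for each $q\mid P$, exactly $g(q)N+R_q$ of them lie in a forbidden class for every $p\mid q$. Here $N\ge0$, and $g$ is multiplicative with $0\le g(p)\le\min(j/p,1/2)$ for some $j\ge1$. If $s\ge C_0j$, the number of elements in no forbidden class is
$$N\prod_{p\mid P}(1-g(p))\,\big(1+O(e^{-s/2})\big)+O\Big(\sum_{q\mid P,\ q\le z^s}|R_q|\Big).$$
The constant $C_0$ and the implied constants are absolute. This is [6, Lemma 6.8 and Theorem 6.9]: the sieve has dimension $2j$ with constant $e^{O(j)}$, so the relative error there is $e^{O(j)-s}$.

**(UB) Few small gaps.** For $0<g\le X$,
$$\#\{p_i\le3X:\ p_{i+1}-p_i\le g\}\ll gX/\log^2X.$$
This follows by summing, over $j\le g$, the classical sieve bound $\#\{p\le3X:\ p+j\text{ prime}\}\ll (j/\varphi(j))X/\log^2X$.

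Now fix $0<\tau\le1/10$ and put
$$w=(\log X)^\tau,\qquad W=\prod_{p\le w,\ p\ne B}p,\qquad \kappa=\frac W{\varphi(W)}\cdot\frac{\pi(2X)-\pi(X)}X .$$
For large $X$ we have $1/(2\log X)\le\kappa\ll\log\log X/\log X$. Let
$$\Omega_b=\{n\in(X,2X]:\ n\equiv b \pmod W\}.$$
When $(b+a,W)=1$, the number $\kappa$ is the natural probability that $n+a$ is prime for $n\in\Omega_b$.

**Proposition 3.** *Fix $\tau$ as above, and fix $A,A'>4$ with $1/A+1/A'<1/4$. Suppose that $M$ is sufficiently large in terms of these, and that $e^{AM}\le w^{1/3}$. Let $b\in\mathbb Z$, and let $\mathcal A\subset[1,\log^2X]$ be a nonempty set of integers with $(b+a,W)=1$ for all $a\in\mathcal A$. Let $(\rho_a)_{a\in\mathcal A}$ be reals, and suppose that*
$$0\le\rho_a\le e^{-AM},\qquad \kappa|\mathcal A|\le M^2,\qquad \sum_{a\in\mathcal A}(\sqrt{\rho_a}-\sqrt\kappa)^2\le M.\tag{3}$$
*Put $\eta=M^{-10}$ and $\Gamma=\max(1,\max_a\rho_a/\kappa)$. Then there is a probability measure $\mathbf P$ on $\Omega_b$ with the following properties.*

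*(i) For $a\in\mathcal A$,*
$$\mathbf P(n+a\text{ prime})=\rho_a+O\big(\eta(\rho_a+\kappa)\big).$$

*(ii) For distinct $a,a'\in\mathcal A$,*
$$\mathbf P(n+a\text{ and }n+a'\text{ prime})\le A'\rho_a\rho_{a'}+O\big(\eta(\rho_a+\kappa)(\rho_{a'}+\kappa)\big).$$

*(iii) For every $\mathcal G\subset\Omega_b$,*
$$|\mathcal G|\ge\mathbf P(\mathcal G)^2\,(2\Gamma)^{-e^{AM}}\,X/W.$$

*The implied constants depend only on $\tau,A,A'$.*

We prove this in Sections 3 and 4. In those sections $o(\cdot)$ refers to $M\to\infty$, which forces $X\to\infty$.

## 3. Almost orthogonal divisor sums

### Parameters

Define $\delta>0$ by $5\delta=1/4-1/A-1/A'$. Fix $4<A_1<A_2<A$ with $1/A_1<1/A+\delta$, and put
$$K=e^{A_1M},\qquad u=e^{A_2M},\qquad z=X^{1/u}.$$
Then $K\le u\le(\log X)^{1/30}$, and
$$K\log u=o(u),\quad u\log u=o(e^{AM}),\quad K^2/w\le\eta,\quad \kappa\le e^{-AM},\quad z>\max(B,\log^2X,e^u).\tag{4}$$
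Put
$$P=\prod_{w<p\le z,\ p\ne B}p,\qquad v=\frac{\varphi(P)}P,\qquad V=\prod_{p\le z}\Big(1-\frac1p\Big).$$
We have $V=v\,\varphi(WB)/(WB)$ and $\varphi(B)/B=1+o(1)$. Together with Mertens' theorem this gives
$$v=(1+o(1))\,\kappa V\log X,\qquad V\log X\asymp u,\qquad \prod_{z<p\le X}\Big(1-\frac1p\Big)^{-1}\le2u.\tag{5}$$

For $U\subset\mathcal A$, let $\nu_p(U)$ be the number of classes modulo $p$ that meet $U$. Let $V_U=\prod_{p\mid P}(1-\nu_p(U)/p)$. A nonzero difference of elements of $\mathcal A$ has at most $2/\tau$ prime factors exceeding $w$. Hence, for $|U|\le4K$,
$$\log\frac{V_U}{v^{|U|}}=\sum_{p\mid P}\Big(\frac{|U|-\nu_p(U)}p+O\Big(\frac{K^2}{p^2}\Big)\Big)\ll\frac{K^2}w,$$
and so
$$V_U=(1+O(\eta))\,v^{|U|}.\tag{6}$$

### The divisor sums

Let $\mathcal N$ be the set of squarefree $d\le X$ with no prime factor $\le z$, including $d=1$. Put
$$\psi_d(n)=\sum_{e\mid(d,n)}\mu(e)e,\qquad \chi(n)=1_{(n,P)=1},\qquad \chi_U(n)=\prod_{a\in U}\chi(n+a).$$
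Note that
$$\chi(n)\psi_d(n)=1\quad\text{if }d\in\mathcal N\text{ and }n>X\text{ is prime}.\tag{7}$$

For a tuple $\mathbf d=(d_a)\in\mathcal N^{\mathcal A}$, write
$$s(\mathbf d)=\{a:d_a>1\},\qquad |\mathbf d|=\prod_a d_a,\qquad \varphi(\mathbf d)=\prod_a\varphi(d_a).$$
Call a real function $y$ on tuples *short* if it vanishes unless $|s(\mathbf d)|\le K$ and $|\mathbf d|\le X^{1/4-\delta}$. For short $y$ define
$$Z_y(n)=\sum_{\mathbf d}\frac{y(\mathbf d)}{\varphi(\mathbf d)}\prod_{a\in s(\mathbf d)}\chi(n+a)\psi_{d_a}(n+a),\qquad \|y\|^2=\sum_{\mathbf d}\frac{y(\mathbf d)^2v^{|s(\mathbf d)|}}{\varphi(\mathbf d)},$$
$$y[S]=\max_{s(\mathbf d)=S}|y(\mathbf d)|,\qquad \operatorname{Err}(y)=\sum_{S,S'\subset\mathcal A}y[S]\,y[S']\,v^{|S\cup S'|}.$$
Write $\langle F\rangle=\frac WX\sum_{n\in\Omega_b}F(n)$, and let $1_{\mathbb P}$ be the indicator function of the primes.

**Lemma 4.** *If $y$ is short, then*
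$$\langle Z_y^2\rangle=(1+O(\eta))\|y\|^2+O\big(e^{-\delta u/3}\operatorname{Err}(y)\big).$$
*If $a_0\in\mathcal A$ and $y(\mathbf d)=0$ whenever $d_{a_0}>1$, then the same formula holds for $\kappa^{-1}\langle1_{\mathbb P}(n+a_0)Z_y^2\rangle$.*

**Proof.** *Step 1: expansion.* Write $\mathbf e\mid n$ to mean that $e_a\mid n+a$ for all $a$. Expanding the $\psi_{d_a}$ gives $Z_y=\sum_S\chi_SF_S$, where
$$F_S(n)=\sum_{\mathbf e\mid n}\alpha_S(\mathbf e),\qquad \alpha_S(\mathbf e)=\prod_a\mu(e_a)e_a\sum_{\substack{s(\mathbf d)=S\\ e_a\mid d_a\ \forall a}}\frac{y(\mathbf d)}{\varphi(\mathbf d)}.$$
The coefficient $\alpha_S(\mathbf e)$ vanishes unless $|S|\le K$, $s(\mathbf e)\subset S$ and $|\mathbf e|\le X^{1/4-\delta}$. For $e\in\mathcal N$ we have
$$e\sum_{d\in\mathcal N,\ e\mid d}\frac1{\varphi(d)}\le\prod_{z<p\le X}\Big(1-\frac1p\Big)^{-1}\le2u.$$
Therefore
$$|\alpha_S(\mathbf e)|\le(2u)^K\,y[S].\tag{8}$$

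Fix $S,S'$ of size at most $K$, and put $U=S\cup S'$. We evaluate the contribution of $\chi_UF_SF_{S'}$ to each of the two averages.

Take $\mathbf e,\mathbf e'$ in the supports of $\alpha_S,\alpha_{S'}$. Put $f_a=[e_a,e'_a]$ and $f=\prod_a f_a\le X^{1/2-2\delta}$. Call the pair *compatible* if the $f_a$ are pairwise coprime. In that case $\mathbf f\mid n$ defines one class modulo $f$. Otherwise $\mathbf f\mid n$ has no solution, because $z>\log^2X$.

*Step 2: counting.* For a compatible pair, apply (FL) with $j=8K$ and $s=\delta u$, so that $z^s=X^\delta$. The remainders satisfy $R_q\ll q$. Their sum $O(X^{2\delta})$ is negligible beside $XV_U/(Wf)\ge X^{1/2+2\delta-o(1)}$. Hence
$$\langle\chi_U1_{\mathbf f\mid n}\rangle=\frac{V_U}f\big(1+O(e^{-\delta u/2})\big).\tag{9}$$
For later use, the same argument with $f=1$ gives
$$\langle\chi_U\rangle\le2v^{|U|}\quad\text{for every }U\subset\mathcal A\text{ with }|U|\le4K.\tag{10}$$

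In the prime case we may assume $a_0\notin U$. The conditions $n\in\Omega_b$ and $\mathbf f\mid n$ then put $n+a_0$ in a reduced class modulo $Wf$. For $p\mid P$, the factor $\chi_U$ excludes $n+a_0$ from exactly $\nu_p(U\cup\{a_0\})-1$ reduced classes modulo $p$. By (6), the sieve density is
$$V_U'=\prod_{p\mid P}\Big(1-\frac{\nu_p(U\cup\{a_0\})-1}{p-1}\Big)=\frac{V_{U\cup\{a_0\}}}v=(1+O(\eta))v^{|U|}.$$
Let $\Delta(q)$ be the largest absolute difference between $(\pi(2X)-\pi(X))/\varphi(q)$ and the number of primes of $(X+a_0,2X+a_0]$ in a reduced class modulo $q$. Then (FL) gives
$$\langle1_{\mathbb P}(n+a_0)\chi_U1_{\mathbf f\mid n}\rangle=\frac{\kappa V'_U}{\varphi(f)}\big(1+O(e^{-\delta u/2})\big)+O\Big(\frac WX\sum_{q\mid P,\ q\le X^\delta}(2K)^{\omega(q)}\Delta(Wfq)\Big).\tag{11}$$
We may replace $\varphi(f)$ by $f$, since $f/\varphi(f)=1+O(u/z)$.

At most $(6K)^{\omega(f)}$ compatible pairs give the same $f$, and $t=fq$ determines $f$ and $q$. So the last term of (11), summed over all compatible pairs, is
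$$\ll\frac WX\sum_{t\le X^{1/2-\delta},\ (t,WB)=1}\mu^2(t)(6K)^{\omega(t)}\Delta(Wt).$$
Shifting the interval by $a_0$ changes each prime count by $O(\log^2X)$. Hence (BV) gives $\sum_t\Delta(Wt)\ll Xe^{-c_0\sqrt{\log X}}$. Trivially $\Delta(Wt)\ll X/\varphi(t)$. By Cauchy–Schwarz, the last display is
$$\ll W\prod_{p\le X}\Big(1+\frac{36K^2}{p-1}\Big)^{1/2}e^{-\frac{c_0}2\sqrt{\log X}}\ll e^{-\frac{c_0}3\sqrt{\log X}}\ll\kappa v^{2K}e^{-u}.$$
Here we used $\log W\ll(\log X)^{1/10}$, $K\le u\le(\log X)^{1/30}$ and $v\ge1/\log X$.

*Step 3: summing the errors.* By (5), the sum of $1/f$ over all pairs, compatible or not, is at most
$$\prod_{z<p\le X}(1+3/p)^{|U|}\le(2u)^{6K}.$$
For an incompatible pair, some prime $p>z$ divides two of the $f_a$. The sum of $1/f$ over these pairs is therefore
$$\ll K^2(2u)^{6K}\sum_{p>z}p^{-2}\ll K^2(2u)^{6K}/z.$$
So we may include the incompatible pairs in the main term. By (8) and (4),
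$$\langle\chi_UF_SF_{S'}\rangle=V_U\sum_{\mathbf e,\mathbf e'}\frac{\alpha_S(\mathbf e)\alpha_{S'}(\mathbf e')}{\prod_a[e_a,e'_a]}+O\big(e^{-\delta u/3}y[S]\,y[S']\,v^{|U|}\big).\tag{12}$$
The same holds for $\kappa^{-1}\langle1_{\mathbb P}(n+a_0)\chi_UF_SF_{S'}\rangle$, with $V_U'$ in place of $V_U$.

*Step 4: the main term.* For squarefree $d,d'$,
$$\sum_{e\mid d,\ e'\mid d'}\frac{\mu(e)e\,\mu(e')e'}{[e,e']}=\varphi(d)\,1_{d=d'}.$$
Indeed, a prime dividing both $d$ and $d'$ contributes the factor $p-1$, and a prime dividing only one contributes $0$. So the sum in (12) equals
$$1_{S=S'}\sum_{s(\mathbf d)=S}\frac{y(\mathbf d)^2}{\varphi(\mathbf d)}.$$
Summing over $S,S'$ and using (6) proves the lemma. ∎

## 4. Proof of Proposition 3

### The one-variable profile

Let $G(t)=\sum_{d\in\mathcal N,\ d\le t}1/\varphi(d)$. For $z\le t\le X$,
$$V\log t\le G(t)\le2V\log t.\tag{13}$$
The lower bound follows from $G(t)/V\ge\sum_{d\le t}\mu^2(d)/\varphi(d)\ge\log t$. The upper bound follows from $G(t)/V\le\prod_{p\le t}(1-1/p)^{-1}$ and $e^\gamma<2$.

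Put
$$\mathcal D=\mathcal N\cap(X^{1/K},X^\eta],\qquad H=\sum_{d\in\mathcal D}\frac1{\varphi(d)\log d},\qquad Y(d)=\frac1{H\log d}\quad(d\in\mathcal D),$$
and let $Y(d)=0$ for $d\notin\mathcal D$. Partial summation and (13) give
$$H=\Big[\frac{G(t)}{\log t}\Big]_{X^{1/K}}^{X^\eta}+\int_{X^{1/K}}^{X^\eta}\frac{G(t)\,dt}{t\log^2t}\ge V\big(\log(\eta K)-1\big)=(1+o(1))A_1MV.$$
With (5), this yields
$$\frac v{H\log X}\le\frac{(1+o(1))\kappa}{A_1M},\qquad 0\le Y(d)\le\frac K{H\log X}\le1.\tag{14}$$
By definition,
$$\sum_d\frac{Y(d)}{\varphi(d)}=1,\qquad \sum_d\frac{Y(d)^2\log d}{\varphi(d)}=\frac1H.\tag{15}$$

### The weight

Put $c_a=\sqrt{\rho_a/\kappa}-1$, so that $\kappa\sum_a c_a^2\le M$ by (3). Put $\theta=1/A+3\delta$ and
$$y(\mathbf d)=1_{|\mathbf d|\le X^\theta}\prod_{a\in s(\mathbf d)}c_aY(d_a),\qquad Z=Z_y .$$
On the support of $y$ we have $|s(\mathbf d)|\le K/4$, so $y$ is short. We shall take $\mathbf P(\{n\})$ proportional to $Z(n)^2$.

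Without the cutoff $|\mathbf d|\le X^\theta$, the function $Z$ would be a product over $a$, and its $a$th factor would equal $1+c_a=\sqrt{\rho_a/\kappa}$ whenever $n+a$ is prime. We now show that the cutoff has little effect.

### The truncation

Let $q_a=vc_a^2\sum_dY(d)^2/\varphi(d)$ and $Q=\prod_a(1+q_a)\ge1$. By (14), (15), (3) and (4),
$$q_a\le K\kappa c_a^2\le K\max(\rho_a,\kappa)\le Ke^{-AM}\le\eta.\tag{16}$$

Consider an auxiliary random tuple $\mathbf d$ with independent coordinates, distributed by
$$\Pr(d_a=1)=\frac1{1+q_a},\qquad \Pr(d_a=d)=\frac{vc_a^2Y(d)^2}{(1+q_a)\varphi(d)}\quad(d\in\mathcal D).$$
The variable $\log|\mathbf d|/\log X$ is a sum of independent variables with values in $[0,\eta]$. By (14) and (15), its mean is at most
$$\frac v{H\log X}\sum_ac_a^2\le\frac{1+o(1)}{A_1}\le\theta-2\delta.$$
Its variance is at most $\eta$ times its mean. Chebyshev's inequality gives
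$$\Pr\big(|\mathbf d|>X^{\theta-\delta}\big)\ll\eta.\tag{17}$$

Let $J\subset\mathcal A$ with $|J|\le2$, and put $\gamma_J=\prod_{j\in J}(1+|c_j|)$. Suppose that $n+j$ is prime for all $j\in J$. By (7), we can sum out the coordinates in $J$ to get $Z(n)=Z_{y_J}(n)$, where
$$y_J(\mathbf d)=1_{s(\mathbf d)\cap J=\emptyset}\;y(\mathbf d)\,t_J(\mathbf d),\qquad t_J(\mathbf d)=\sum_{\substack{(e_j)\in(\{1\}\cup\mathcal D)^J\\|\mathbf d|\prod_j e_j\le X^\theta}}\ \prod_{j:\,e_j>1}\frac{c_jY(e_j)}{\varphi(e_j)}.$$
In particular $y_\emptyset=y$.

By (15), $|t_J|\le\gamma_J$ always. If $|\mathbf d|\le X^{\theta-\delta}$, the size condition in $t_J$ holds automatically because $2\eta\le\delta$. In that case $t_J(\mathbf d)=\prod_{j\in J}(1+c_j)$.

Now $\|y_J\|^2/Q$ is exactly the mean of
$$1_{|\mathbf d|\le X^\theta}\,1_{s(\mathbf d)\cap J=\emptyset}\,t_J(\mathbf d)^2$$
for our random tuple. So (16) and (17) give
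$$\|y_J\|^2=Q\Big(\prod_{j\in J}\frac{\rho_j}\kappa+O(\eta\gamma_J^2)\Big).\tag{18}$$

Next, $y_J[S]\le\gamma_J\prod_{a\in S}|c_a|$ by (14). Also $v\sum_a(1+|c_a|)^2\ll uM^2$ by (3) and (5). Grouping the pairs $S,S'$ by their union $U$ gives
$$\operatorname{Err}(y_J)\le\gamma_J^2\sum_{|U|\le2K}\ \prod_{a\in U}v(2|c_a|+c_a^2)\le\gamma_J^2u^{O(K)}\le\eta\gamma_J^2e^{\delta u/3}.\tag{19}$$

### Proof of (i)

Lemma 4, (18) and (19), with $J=\emptyset$ and then $J=\{a\}$, give
$$\langle Z^2\rangle=Q(1+O(\eta))\ge\tfrac12,\qquad \langle1_{\mathbb P}(n+a)Z^2\rangle=Q\big(\rho_a+O(\eta\kappa(1+|c_a|)^2)\big).$$
So $\mathbf P$ is well defined. Since $\kappa(1+|c_a|)^2\ll\rho_a+\kappa$, property (i) follows.

### Proof of (ii)

Let $J=\{a,a'\}$, $\vartheta=1/A'+\delta$ and $G_1=G(X^\vartheta)-1$. By (13) and (5), we have $G_1\ge1$ and $v/G_1\le A'\kappa$. Define
$$\Phi(n)=\frac{\chi(n)}{G_1}\sum_{d\in\mathcal N,\ 1<d\le X^\vartheta}\frac{\psi_d(n)}{\varphi(d)}.$$
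By (7), $\Phi=1$ at primes exceeding $X$. Therefore
$$1_{\mathbb P}(n+a)1_{\mathbb P}(n+a')Z(n)^2\le1_{\mathbb P}(n+a)\big(Z_{y_J}(n)\Phi(n+a')\big)^2.$$

We have $Z_{y_J}(n)\Phi(n+a')=Z_{y^*}(n)$, where
$$y^*(\mathbf d)=G_1^{-1}\,1_{1<d_{a'}\le X^\vartheta}\;y_J(\tilde{\mathbf d})$$
and $\tilde{\mathbf d}$ is $\mathbf d$ with $d_{a'}$ replaced by $1$. The function $y^*$ is short, because $\theta+\vartheta=1/4-\delta$ and $K/4+1\le K$. It vanishes when $d_a>1$. Moreover
$$\|y^*\|^2=\frac v{G_1}\|y_J\|^2,\qquad \operatorname{Err}(y^*)=\frac v{G_1^2}\operatorname{Err}(y_J).$$
Lemma 4, (18) and (19) now give
$$\langle1_{\mathbb P}(n+a)1_{\mathbb P}(n+a')Z^2\rangle\le A'\kappa^2Q\Big(\frac{\rho_a\rho_{a'}}{\kappa^2}+O(\eta\gamma_J^2)\Big).$$
Dividing by $\langle Z^2\rangle$ proves (ii).

### Proof of (iii)

We bound $F_S(n)$ pointwise, for $|S|\le K$. Each $n+a\le3X$ has at most $2u$ prime factors exceeding $z$. So there are at most $2uK$ pairs $(a,p)$ with $a\in S$, $p>z$ and $p\mid n+a$. A tuple $\mathbf e$ that contributes to $F_S(n)$ is determined by a set of at most $u$ such pairs. By (8) and $|c_a|\le\sqrt\Gamma$,
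$$|F_S(n)|\le(2uK+1)^u(2u)^K\Gamma^{K/2}\le u^{O(u)}\Gamma^{K/2}.$$
By (10) and $v|\mathcal A|\ll uM^2$,
$$\Big\langle\Big(\sum_{|S|\le K}\chi_S\Big)^4\Big\rangle\le2\sum_{|U|\le4K}(15v)^{|U|}\le u^{O(K)}.$$
Hence, by (4),
$$\langle Z^4\rangle\le u^{O(u)}\Gamma^{2K}\le\tfrac14(2\Gamma)^{e^{AM}}.$$
Cauchy–Schwarz gives
$$\mathbf P(\mathcal G)^2\le\frac{W|\mathcal G|}X\cdot\frac{\langle Z^4\rangle}{\langle Z^2\rangle^2}.$$
Since $\langle Z^2\rangle\ge1/2$, this proves (iii) and completes the proof of Proposition 3. ∎

## 5. Proof of Theorem 1

Put $\xi=\varepsilon/100$ and $X=x/3$. For a real interval $I$ of length $|I|$, write
$$I(b)=\{a\in I\cap\mathbb Z:\ (b+a,W)=1\}.$$
Apply (FL) to the primes dividing $W$, with $j=1$ and $s=1/(4\tau)$. The remainders total $O((\log X)^{1/4})$. So we can fix $\tau=\tau(\xi)$ small enough that, for large $X$ and every $b$,
$$(1-\xi)\frac{|I|}{\log X}\le\kappa\,\#I(b)\le(1+\xi)\frac{|I|}{\log X}\qquad\text{whenever }|I|\ge\sqrt{\log X}.\tag{20}$$

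Take $A=4+\xi$, and fix any $A'>4$ with $1/A+1/A'<1/4$. Let $L_0$ be large in terms of $\varepsilon$. Implied constants in this section depend on $\varepsilon$ but not on the choice of $L_0$. Put
$$L=\max(\lambda,m,L_0),\qquad R=(1+\xi)L,\qquad M=(1+5\xi)L,\qquad k_1=\lceil Re^{AM}\rceil .$$

We take $C=e^{5L_0}$ and $c=\tau/20$. Since $AM\le(4+22\xi)L$, the condition $e^{AM}\le w^{1/3}$ holds for large $x$. Since $k\ge e^{(4+100\xi)L}$, the ratio $k_1(\log k_1)/k$ is as small as we wish once $L_0$ is large.

Put
$$h=\lambda\log X\ge k/2,\qquad I_1=(0,h],\qquad I_0=(h,(2+\xi)h].$$
Call an integer $n\in(X,2X]$ *good* if $n+I_1$ contains at least $m+1$ primes and $n+I_0$ contains none.

### Step 1: there are at least $\lambda_*^{5k_1}X$ good integers

For suitable classes $b$ we apply Proposition 3 with $\mathcal A=\mathcal A_0\cup\mathcal A_1$. Here $\mathcal A_0=I_0(b)$, and $\mathcal A_1\subset I_1(b)$ is chosen below. We set
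$$\rho_a=0\quad(a\in\mathcal A_0),\qquad \rho_a=R/|\mathcal A_1|\quad(a\in\mathcal A_1).$$
Write $\ell_i=\kappa|\mathcal A_i|$. We shall arrange that
$$|\mathcal A_1|\ge k_1,\qquad \ell_1\le R,\qquad \ell_0-\ell_1\le4\xi L.\tag{21}$$
These conditions imply (3). Indeed, $\rho_a\le R/k_1\le e^{-AM}$ and $\ell_0+\ell_1\le2M$, while
$$\sum_a(\sqrt{\rho_a}-\sqrt\kappa)^2=\ell_0+(\sqrt R-\sqrt{\ell_1})^2\le\ell_0+R-\ell_1\le M.$$

Let $N_i$ be the number of primes in $n+\mathcal A_i$, and let $\mathbf E$ denote expectation under $\mathbf P$. By (i) and (ii),
$$\mathbf EN_1=R+O(\eta M)\ge m+1,\qquad \mathbf EN_0\ll\eta M,\qquad \mathbf EN_1^2\ll M^2 .$$
Let $\mathcal G=\{N_1\ge m+1,\ N_0=0\}$. Every $n\in\mathcal G$ is good, since $n+a$ is composite when $(b+a,W)>1$. Pointwise,
$$N_1\le m+N_11_{N_0\ge1}+N_11_{\mathcal G}.$$
Taking expectations and using Cauchy–Schwarz, we get
$$1\ll M\sqrt{\eta M}+M\sqrt{\mathbf P(\mathcal G)}.$$
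The first term is $M^{-7/2}$, so $\mathbf P(\mathcal G)\gg M^{-2}$. By (iii), the number of good integers in $\Omega_b$ is
$$\gg M^{-4}(2\Gamma)^{-e^{AM}}X/W.\tag{22}$$
It remains to choose $b$ and $\mathcal A_1$.

*Case 1: $h\ge\sqrt{\log X}$.* Use every class $b$ modulo $W$, with $\mathcal A_1=I_1(b)$. By (20),
$$(1-\xi)\lambda\le\ell_1\le(1+\xi)\lambda,\qquad \ell_0\le(1+\xi)^2\lambda,\qquad |\mathcal A_1|\gg\frac{\sqrt{\log X}}{\log\log X}.$$
Since $k_1\ll M(\log X)^{1/30}$, this gives (21). Also $2\Gamma=2R/\ell_1\le4L/\lambda\le\lambda_*^{-L}$. Summing (22) over $b$ gives $\gg M^{-4}\lambda_*^{k_1}X$ good integers.

*Case 2: $h<\sqrt{\log X}$.* Let $\mathcal A_1$ consist of the first $k_1$ primes exceeding $k_1$. These are $O(k_1\log k_1)$, so they lie in $I_1$. They occupy at most $\min(k_1,p-1)$ classes modulo any prime $p$.

Use the classes $b$ for which $\mathcal A_1\subset I_1(b)$. Their proportion among all classes modulo $W$ is at least
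$$\prod_{p\le2k_1}\frac1p\prod_{2k_1<p\le w}\Big(1-\frac{k_1}p\Big)\ge16^{-k_1}\exp\Big(-2k_1\sum_{p\le w}\frac1p\Big)\ge(\log X)^{-k_1}.$$
Here $\ell_0,\ell_1\le3\kappa h\le1$, so (21) holds. Since $\lambda<(\log X)^{-1/2}$, we also have $2\Gamma\le2/\kappa\le4\log X\le\lambda_*^{-2}$. Summing (22) over these $b$ gives $\gg M^{-4}\lambda_*^{4k_1}X$ good integers.

Since $\lambda_*\le1/2$ and $k_1\ge e^M$, both cases give at least $\zeta X$ good integers, where $\zeta=\lambda_*^{5k_1}$.

### Step 2: intervals with exactly $m$ primes

For a good $n$, let $p_i<\dots<p_{i+m}$ be the last $m+1$ primes in $n+I_1$. Then
$$X<p_i\le2X+h,\qquad p_{i+m}\le p_i+h,\qquad p_{i+m+1}>p_i+(1+\xi)h.\tag{23}$$
Each $p_i$ arises from at most $h$ values of $n$. So at least $\zeta X/h$ primes satisfy (23).

For $X<N\le x$, both $\lambda\log N$ and $\lambda\log x$ lie in $[h,(1+\xi/2)h]$. If $t$ is in this range and (23) holds, then $(p_i,p_i+t]$ contains exactly $m$ primes. Moreover
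$$\frac{\zeta X}h\ge\frac{\zeta\,\pi(x)}{4L}\ge\lambda_*^{6k_1}\pi(x)\ge\lambda_*^k\,\pi(x).$$
This proves (2).

For (1), put $g=c_1\zeta h/L^2$, where $0<c_1\le\xi/2$ is a small constant depending only on $\varepsilon$. By (UB), the number of $p_i\le3X$ with $p_{i+1}-p_i\le g$ is
$$\ll\frac{gX}{\log^2X}=c_1\frac{\lambda^2}{L^2}\cdot\frac{\zeta X}h .$$
So, for small $c_1$, at least $\zeta X/(2h)$ primes satisfy both (23) and $p_{i+1}-p_i>g$.

Take such a prime, an integer $N\in[p_i,p_i+g]$, and $t\in[h,(1+\xi/2)h]$. Then $X<N\le x$, and
$$p_i\le N<p_{i+1},\qquad p_{i+m}\le N+t\le p_i+(1+\xi)h<p_{i+m+1}.$$
Hence $(N,N+t]$ contains exactly $m$ primes.

Each such prime supplies $\lfloor g\rfloor+1\ge g$ integers $N$, and different primes supply different integers. Their total number is at least
$$\frac{c_1\zeta^2X}{2L^2}\ge\lambda_*^{11k_1}x\ge\lambda_*^k\,x.$$
This proves (1). ∎

## 6. Proof of Theorem 2

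Put $X=x/3$, and fix $\tau$ so that (20) holds with $\xi=1/100$. In both parts we use every class $b$ modulo $W$.

**(a)** Take $A=A'=9$. Let $\ell=C_1Tr^2$, where $C_1$ is a large absolute constant. Put
$$M=2\ell,\qquad I=(0,\ell\log X],\qquad \mathcal A=I(b),\qquad \rho_a=\rho=4r/|\mathcal A|.$$
By (20), $\ell/2\le\kappa|\mathcal A|\le2\ell$, and so $\kappa/M\le\rho\le\kappa$. If $c$ is small enough, Proposition 3 applies, with $\Gamma=1$. The implied constants below do not depend on $C_1$.

Let $N$ be the number of primes in $n+I$. By (i) and (ii), $\mathbf EN\ge3r$ and $\mathbf EN^2\ll r^2$. Cauchy–Schwarz gives $\mathbf P(N>r)\gg1$.

By (20), there are $O(|\mathcal A|T/\kappa)$ pairs of elements of $\mathcal A$ at distance at most $2T\log X$. By (ii), the probability that $n+I$ contains two primes this close is
$$\ll\rho^2|\mathcal A|T/\kappa\ll r^2T/\ell=1/C_1.$$
So, for large $C_1$, with probability $\gg1$ the interval $n+I$ contains $r+1$ consecutive primes whose gaps all exceed $2T\log X\ge T\log x$.

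By (iii), summed over $b$, this happens for $\gg2^{-e^{9M}}X$ integers $n$. Each initial prime arises from at most $\ell\log X$ of them. This proves (a).

**(b)** Translating the $\beta_j$ and shrinking $\sigma$, we may assume that $\beta_1>0$ and that the intervals
$$I_j=\big(\beta_j\log X,\ (\beta_j+\sigma/2)\log X\big]\qquad(1\le j\le5)$$
are disjoint. Put $I=(0,(\beta_5+\sigma)\log X]$ and $\mathcal A=I(b)$. Let $\rho_a=4/\#I_j(b)$ for $a\in I_j(b)$, and let $\rho_a=0$ for all other $a\in\mathcal A$.

Take $A=40$ and $A'=9/2$. By (20), both $\Gamma$ and $\sum_a(\rho_a+\kappa)$ are bounded in terms of $\beta_5$ and $\sigma$. So Proposition 3 applies for any large fixed $M$, once $X$ is large. The implied constants in the terms $O(\eta)$ below do not depend on $M$.

Let $N_j$ count the primes in $n+I_j$, and let $N=\sum_jN_j$. By (i) and (ii),
$$\mathbf EN=20+O(\eta),\qquad \sum_j\mathbf EN_j^2\le380+O(\eta),\qquad \mathbf EN^2\le1820+O(\eta).$$
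Let $\mathcal E$ be the event that at least two of the $N_j$ are positive. Outside $\mathcal E$ we have $N^2=\sum_jN_j^2$. Hence
$$\mathbf EN\le\Big(\sum_j\mathbf EN_j^2\Big)^{1/2}+\big(\mathbf EN^2\cdot\mathbf P(\mathcal E)\big)^{1/2},$$
and so
$$\mathbf P(\mathcal E)\ge\frac{(20-\sqrt{380})^2}{1820}-O(\eta).$$
By (i), the probability that $n+I$ contains a prime outside the five intervals $n+I_j$ is $O(\eta)$.

Fix $M$ large. Then, with probability at least $10^{-4}$, two consecutive primes lie in $n+I_j$ and $n+I_l$ for some $j<l$. Their difference is within $(\sigma/2)\log X$ of $(\beta_l-\beta_j)\log X$.

By (iii), summed over $b$, this happens for $\gg X$ integers $n$. Each pair of primes arises from $O(\log X)$ values of $n$. We obtain $\gg\pi(x)$ such gaps below $x$, for every large $x$. Since $\log p_i=\log X+O(1)$ for these primes, (b) follows. ∎
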